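\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\LC}{\operatorname{LC}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cl}[1]{\langle #1\rangle}

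\begin{document}

\title[Rationally connected varieties]
{Rationally connected varieties over totally real
and totally $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

This paper establishes a local--global principle for R-equivalence
on rationally connected varieties over the field of all totally real,
or all totally $p$-adic, algebraic numbers. We then use it to determine
the Chow group of zero cycles over these fields.

A variety is rationally connected if, over an algebraically closed field,
any two of its points lie on a rational curve \cite{KMM}.
Over a smaller field one wants to know which pairs of points can be joined
by rational curves defined over that field.
The geometry of these varieties is developed in \cite[IV.3]{Kol96},
and their arithmetic is surveyed in \cite{CT11, Wit}.
We use the following terminology, which is suited to every characteristic.

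\begin{defn}\label{basic.defn}
Let $X$ be a smooth, projective, geometrically connected variety
of positive dimension over a field $k$.
A morphism $f:\p^1\to X$ is {\it very free} if $f^*T_X$ is ample.
If such an $f$ exists over $\bar k$, then $X$ is
{\it separably rationally connected}, abbreviated {\it SRC}.
In characteristic 0 this is the same as rationally connected.

{\it R-equivalence} \cite{Manin} is the smallest equivalence relation
on $X(k)$ which identifies $f(0)$ with $f(\infty)$
for every $k$-morphism $f:\p^1\to X$. The set of classes is $X(k)/R$.
\end{defn}

\begin{defn}\label{kS.defn}
Let $k$ be a global field and $S$ a finite set of its places.
We write $k^S$ for the largest separable algebraic extension of $k$
in which every $v\in S$ splits completely.
For $k=\Q$, the choice $S=\{\infty\}$ gives the field $\Q^{tr}$ of
{\it totally real numbers}, and $S=\{p\}$ gives the field of
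{\it totally $p$-adic numbers}.

For $v\in S$, the $k$-embeddings $\sigma:k^S\to k_v$ form a profinite set
$\Sigma_v$. The set of locally constant functions from $\Sigma_v$
to a set $E$ is denoted by $\LC(\Sigma_v,E)$.
\end{defn}

Each embedding $\sigma$ gives an obstruction to joining two points
over $k^S$. As an illustration, let $X$ be a smooth projective model over $\Q$ of
$$
y^2+z^2=u^3-u.
$$
Then $X(\R)$ has two connected components, one over $-1\leq u\leq 0$ and one
over $u\geq 1$. Put $\tau=(1+\sqrt 5)/2$.
The two real embeddings of $\Q(\sqrt5)$ send the point
$(u,y,z)=(\tau,\tau,0)$ to different components.
Hence no totally real field makes it R-equivalent to a point of $X(\Q)$.

Our main result says that there are no other obstructions,
and that these are independent of each other.

\begin{thm}\label{main.thm}
Let $k$ be a global field, $S$ a finite set of places and
$X\subset\p^N$ an SRC variety over $k$.
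\begin{enumerate}
\item Sending $x$ to the functions $\sigma\mapsto[\sigma(x)]$
gives a bijection
$$
X(k^S)/R\ \longrightarrow\ \prod_{v\in S}\LC\bigl(\Sigma_v,\ X(k_v)/R\bigr).
$$
\item There is a constant $D=D(X,S)$ such that any two R-equivalent points of
$X(k^S)$ are joined by a chain of two very free curves
of degree $\leq D$, defined over $k^S$.
\end{enumerate}
\end{thm}

\begin{rem}\label{main.rem}
(1) Let $k'\subset k^S$ be a finite extension of $k$ and $S'$ the set of its places
above $S$. Then $k'^{S'}=k^S$, and the completions of $k'$ at $S'$
are the fields $k_v$, $v\in S$. So the theorem covers
every SRC variety over $k^S$.

(2) The sets $X(k_v)/R$ are finite by \cite{Kol99}.
In contrast, $X(k^S)/R$ is often infinite, as it is for the surface above.
Nevertheless, (\ref{main.thm}.2) shows that R-equivalence is
a diophantine relation on $X(k^S)$.

(3) Over $k$ itself the map $X(k)/R\to\prod_v X(k_v)/R$
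need not be injective, even if all places are used.
For tori, its kernel is a Tate--Shafarevich group \cite{CTS}.
\end{rem}

Two kinds of earlier results are close to (\ref{main.thm}).
Koll\'ar and Szab\'o \cite{KS} prove that R-equivalence is trivial
over perfect pseudo-algebraically closed (PAC) fields.
This is the situation with no local conditions.
Moret-Bailly \cite{MB01, MB03} studies R-equivalence of torsors
under finite groups over local fields and other large fields;
geometrically, this is the case of the quotients $\A^n/G$.
As far as we know, the question of what happens for an arbitrary
SRC variety in the presence of local conditions has remained open.

In terms of finite extensions, the result reads as follows.

\begin{cor}\label{finite.cor}
Let $k,S,X$ be as in (\ref{main.thm}) and $E/k$ a finite Galois extension.
Assume that $x,y\in X(k)$ are R-equivalent over $k_v$ for every $v\in S$.
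Then they are R-equivalent over a finite Galois extension of $k$
which is completely split at $S$ and linearly disjoint from $E$.
\end{cor}

We turn next to $\CH_0^0(X)$, the group of zero cycles of degree 0
modulo rational equivalence. Applying (\ref{main.thm})
to symmetric powers gives:

\begin{thm}\label{CH.thm}
Let $k$ be a number field, $S$ a finite set of places and
$X$ a smooth, projective, rationally connected variety over $k$.
Then base change gives an isomorphism
$$
\CH_0^0(X_{k^S})\ \cong\ \prod_{v\in S}\LC\bigl(\Sigma_v,\ \CH_0^0(X_{k_v})\bigr).
$$
\end{thm}

Over $\R$ the local terms are topological. The R-equivalence classes are the
connected components of $X(\R)$ by \cite{Kol99}. If there are $s\geq1$
of them, then $\CH_0^0(X_{\R})\cong(\Z/2)^{s-1}$ by \cite{CTI}.
This gives a complete answer over $\Q^{tr}$.

\begin{cor}\label{real.cor}
Let $X$ be a smooth, projective, rationally connected variety over $\Q$
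such that $X(\R)$ has $s\geq 1$ connected components. Then
\begin{align*}
X(\Q^{tr})/R&\cong\LC\bigl(\Sigma_\infty,\pi_0(X(\R))\bigr),\\
\CH_0^0(X_{\Q^{tr}})&\cong\LC\bigl(\Sigma_\infty,(\Z/2)^{s-1}\bigr).
\end{align*}
Thus each of them is trivial if and only if $X(\R)$ is connected.\qed
\end{cor}

The method also applies to fields which are not algebraic over a global field.
A field $K$ of characteristic 0 is {\it pseudo real closed} if every
smooth, geometrically irreducible $K$-variety with a point in each real closure
of $K$ has a $K$-point. Using $p$-adic closures instead, one gets the
{\it pseudo $p$-adically closed} fields.

\begin{thm}\label{PRC.thm}
Let $X$ be a smooth, projective, rationally connected variety over a
pseudo real closed (resp.\ pseudo $p$-adically closed) field $K$.
Two points of $X(K)$ are R-equivalent if and only if they are R-equivalent
over every real (resp.\ $p$-adic) closure of $K$.
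\end{thm}

\begin{say}[Open problems]
Our arguments produce no rational curves over the global field $k$ itself.
In particular, they do not decide whether $X(k)/R$ is finite;
see \cite[\S10]{CT11} for this problem.

The restriction to number fields in (\ref{CH.thm})
comes from the proof, which uses resolution of singularities and the fact
that a local field of characteristic 0 has only finitely many extensions
of given degree.

\begin{ques}
Is (\ref{CH.thm}) true for SRC varieties over global fields
of positive characteristic?
\end{ques}
\end{say}

\begin{say}\label{strategy.say}
Let $X\subset \p^N$ be an SRC variety over a field $k$.
The very free maps form an open subscheme $M\subset\Hom(\p^1,X)$.
The morphism $M\to X\times X$ given by
$f\mapsto(f(0),f(\infty))$ is smooth \cite[II.3.5]{Kol96}.
For $x,y\in X(k)$ set
$$
M_x=\{f\in M: f(0)=x\},\qquad M_{x,y}=\{f\in M_x: f(\infty)=y\}.
$$
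These are smooth $k$-schemes, and
$\ev:M_x\to X$, $f\mapsto f(\infty)$, is smooth.
A superscript $\leq d$ indicates the quasi-projective, open and closed part
where the degree is at most $d$.

Points over $k^S$ are supplied by the theorem of Moret-Bailly,
recalled in (\ref{known.say}.3). It applies to geometrically irreducible
varieties, whereas $M_{x,y}$ has infinitely many components.
If $x,y$ are R-equivalent over each $k_v$, then each $M_{x,y}(k_v)$
is nonempty. However, these local points may lie on different components,
and none of the corresponding geometric components need be defined over $k$.
Our task is to find one geometrically irreducible family
which has points at all places of $S$.
\end{say}

Such a family exists over any infinite field.
Recall from \cite{Pop} that a field $K$ is {\it large} if the $K$-points of a
smooth, irreducible $K$-variety are Zariski dense as soon as there is one.
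Local fields, real closed fields and $p$-adically closed fields are large.

\begin{thm}\label{geom.thm}
Let $X\subset\p^N$ be an SRC variety over an infinite field $k$ and $x,y\in X(k)$.
Let $T\subset M_{x,y}^{\leq d}$ be a possibly empty subscheme which is
finite and \'etale over $k$. Then there is a $k$-variety $W$ with the following
properties.
\begin{enumerate}
\item $W$ is smooth and geometrically irreducible.
\item There is a morphism $W\to M_x\times_X M_y$. That is, $W$ parametrizes
pairs $(f,f')$ of very free curves with $f(0)=x$, $f'(0)=y$ and
$f(\infty)=f'(\infty)$.
\item If $K\supset k$ is large and $T(K)\neq\emptyset$, then $W(K)\neq\emptyset$.
\item The degrees of $f,f'$ are bounded in terms of $X$, $d$ and $\deg T$.
The same bound is valid over every extension of $k$.
\end{enumerate}
\end{thm}

\begin{rem}
A geometrically irreducible family of rational curves through $x$ and $y$
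is constructed in \cite{KS}. The new feature here is (\ref{geom.thm}.3).
\end{rem}

\begin{say}[Results that we use]\label{known.say}
Let $X$ be an SRC variety over a field $F$.
\begin{enumerate}
\item If $F$ is large and $x,y\in X(F)$ are R-equivalent, then
$M_{x,y}(F)\neq\emptyset$. This is \cite[Thm.23]{Kol04},
applied to two distinct points of $X\times\p^3$ lying over $x$ and $y$.

\item If $F$ is a local field, archimedean or not, then every R-equivalence class
is open and closed in the compact space $X(F)$ \cite{Kol99}.

\item Let $k$ be a global field, $S$ a finite set of places and $W$ a smooth,
geometrically irreducible $k$-variety. For $v\in S$ let
$\Omega_v\subset W(k_v)$ be open and nonempty.
Then there is a $w\in W(k^S)$ such that $\sigma(w)\in\Omega_v$
for every $v\in S$ and every $\sigma\in\Sigma_v$
\cite[Thm.1.3]{MB89}.

\item If $F$ is algebraically closed and $x\in X(F)$, then
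$M_x$ has an irreducible component $G$ such that the generic fiber of
$\ev:G\to X$ is geometrically irreducible. This is due to
Koll\'ar \cite[Thm.3]{Kol03}; for the present formulation see
\cite[Prop.3.2]{TX}.

\item Let $C\to B$ be a flat, projective family of nodal curves over $F$ and
$Z\subset C$ a disjoint union of sections lying in the smooth locus.
The restriction map $\Hom_B(C,X_B)\to\Hom_B(Z,X_B)$ is smooth at
$\phi:C_b\to X$ if $H^1(C_b,\phi^*T_X(-Z_b))=0$
(cf.\ \cite[II.1.7]{Kol96}).
\end{enumerate}
\end{say}

The subscheme $T$ will be obtained as a linear section.
For a reduced, locally closed $Y\subset\p^m$, let $\deg Y$ be the sum of the
degrees of the irreducible components of its closure.
This number is bounded on the fibers of a family of finite type.
We fix a projective embedding of each $M^{\leq d}$ and obtain a constant
$B(d)$ such that
$$
\deg M_x^{\leq d}\leq B(d)\quad\mbox{and}\quad \deg M_{x,y}^{\leq d}\leq B(d)
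$$
for all points $x,y$ of $X$, with values in any extension of $k$.

\begin{lem}\label{slice.lem}
Let $Y\subset\p^m$ be smooth and locally closed over an infinite field $k$.
Then there is a finite \'etale subscheme $T\subset Y$ of degree
$\leq\deg Y$ which meets every irreducible component of $Y$.

If $k$ is a global field and $Y(k_v)\neq\emptyset$ for all $v$ in a
finite set $S$, then we can also arrange that $T(k_v)\neq\emptyset$
for all $v\in S$.
\end{lem}

\begin{proof}
Let $Y_e$ be the union of the $e$-dimensional components of $Y$.
A general linear subspace $\Lambda_e$ of codimension $e$
meets $Y_e$ transversally, in $\deg Y_e$ geometric points, and it meets
each component. Take $T=\bigcup_e(Y_e\cap\Lambda_e)$.

For the second part, choose for each $v\in S$ an $e$
with $Y_e(k_v)\neq\emptyset$.
By the implicit function theorem, the subspaces which meet $Y_e$
transversally at some $k_v$-point form a nonempty open set of $k_v$-points of
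the Grassmannian. Weak approximation, applied to the Zariski open set of
general subspaces, gives $\Lambda_e$ over $k$ which lie in all of these sets.
\end{proof}

\begin{say}[Proof of (\ref{geom.thm}) $\Rightarrow$ (\ref{main.thm})]
\label{main.proof}
A point $x\in X(k^S)$ is defined over a finite extension $k'\subset k^S$,
and $\sigma(x)$ depends only on $\sigma|_{k'}$. So the map in (\ref{main.thm}.1)
is well defined.

We start with surjectivity. Given locally constant functions $c_v$ on $\Sigma_v$,
choose a finite $k'\subset k^S$ such that $c_v(\sigma)$ depends only
on $\sigma|_{k'}$. The $k$-embeddings $k'\to k_v$ correspond to the places of $k'$
above $v$. Thus we are given one R-equivalence class
for each place in $S'$. These classes are open by (\ref{known.say}.2).
Applying (\ref{known.say}.3) to $X_{k'}$, we get a point of $X(k^S)$
which maps to $(c_v)$.

For $v\in S$, the set of R-equivalent pairs in $X(k_v)\times X(k_v)$
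is compact by (\ref{known.say}.2). By (\ref{known.say}.1) it is
the increasing union of the images of $M^{\leq d}(k_v)$. These are open since
$M\to X\times X$ is smooth. Hence there is a $d=d(X,S)$ such that
every R-equivalent pair over $k_v$, $v\in S$, is joined
by a very free $k_v$-curve of degree $\leq d$.

Now let $x,y\in X(k^S)$ have the same image in (\ref{main.thm}.1),
and let $k'\subset k^S$ be a finite extension over which both are defined.
The $k'$-scheme $M_{x,y}^{\leq d}$ has a point at every place of $S'$.
By (\ref{slice.lem}), so does a finite \'etale subscheme
$T\subset M_{x,y}^{\leq d}$ of degree $\leq B(d)$.
Observe that this bound does not depend on the size of $S'$.

Let $W$ be the $k'$-variety given by (\ref{geom.thm}).
It has a point at every place of $S'$ by (\ref{geom.thm}.3), so
$W(k^S)\neq\emptyset$ by (\ref{known.say}.3).
A $k^S$-point of $W$ is a chain of two very free curves from $x$ to $y$.
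This proves injectivity. By (\ref{geom.thm}.4) the degrees of these curves
are bounded in terms of $X$ and $d$, which proves (\ref{main.thm}.2).\qed
\end{say}

\begin{say}[Main steps of the proof of (\ref{geom.thm})]
The variety $W$ is built in four steps.
\begin{enumerate}
\item In (\ref{step1.lem}) we make (\ref{known.say}.4) uniform in $x$.

\item In (\ref{step2.say}) we attach all the curves of $T$, together with
some auxiliary ones, to a line which is contracted to $x$.
The deformations of this comb form a geometrically irreducible family.
Combs with conjugate teeth were introduced in \cite{Kol99}.

\item In (\ref{step3.say}) we add a marked point which moves along the curve.
On a smooth member it can go anywhere, so in the limit it can lie on any tooth.
Placing it on an auxiliary tooth proves that evaluation at the marked point has
geometrically irreducible generic fiber. Over algebraically closed fields, this
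argument appears in \cite[Lem.3.1]{TX}.
Placing it on a tooth coming from $T$ gives the required rational points.

\item In (\ref{step4.say}) we do this at $x$ and at $y$, and take
the fiber product over $X$. As in \cite{KS}, the two points are thus
connected by reducible curves. This lets us work with generic fibers only,
although $x$ and $y$ may be in special position.
\end{enumerate}
\end{say}

\begin{lem}\label{step1.lem}
Let $X\subset\p^N$ be an SRC variety over $k$. There is a $d_0$ such that,
for every geometric point $x$ of $X$, the component $G$ in (\ref{known.say}.4)
can be chosen inside $M_x^{\leq d_0}$.
\end{lem}

\begin{proof}
By noetherian induction, it is enough to find a bound on a dense open subset
of any given integral closed subscheme $Z\subset X$.
Apply (\ref{known.say}.4) at a geometric generic point of $Z$.
The resulting component is defined over a finite extension of $k(Z)$.
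So there is a dominant morphism $Z'\to Z$ from an integral $k$-scheme
of finite type such that the component spreads out to an open subscheme
$\mathcal G\subset Z'\times_X M^{\leq e}$, for some $e$.
Here $M$ maps to $X$ by $f\mapsto f(0)$.

The generic fibers of $\mathcal G\to Z'$ and of $\mathcal G\to Z'\times X$
are geometrically irreducible. By \cite[9.7.7]{EGA}, the same holds for the
fibers over dense open subsets of $Z'$ and of $Z'\times X$.
Hence, for $z$ in a dense open subset of $Z'$, the component
containing $\mathcal G_z$ has the desired property.
\end{proof}

Steps 2 and 3 together prove the following.

\begin{prop}\label{onepoint.prop}
Let $X\subset\p^N$ be an SRC variety over an infinite field $k$ and $x\in X(k)$.
Let $T\subset M_x^{\leq d}$ be finite and \'etale over $k$.
Then there are a smooth, geometrically irreducible $k$-variety $V$ and a morphism
$V\to M_x$ such that
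\begin{enumerate}
\item the composite $\ev:V\to X$ is smooth, with geometrically irreducible
generic fiber;
\item for every large field $K\supset k$ and every $f\in T(K)$, there is a point
of $V(K)$ which $\ev$ maps to $f(\infty)$;
\item the curves parametrized by $V$ have degree at most $d\deg T+d_0B(d_0)$.
\end{enumerate}
\end{prop}

\begin{say}[Step 2: the comb]\label{step2.say}
By (\ref{slice.lem}) there is a finite \'etale $T_0\subset M_x^{\leq d_0}$
of degree $\leq B(d_0)$ which meets every irreducible component.
Since $T_0(\bar k)$ is Galois invariant, it has a point on every geometric
component. In particular, there is a $g\in T_0(\bar k)$ lying on a component
$G$ as in (\ref{step1.lem}).

Let $T_1\subset M_x$ be the reduced union of $T$ and $T_0$.
It is finite and \'etale, and it carries a universal map $\p^1\times T_1\to X$.
As $k$ is infinite, we can also embed $T_1$ into $\A^1\setminus\{0\}\subset\p^1$.
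Let $h$ be the monic polynomial defining its image.

Let $\cC$ be the blow up of $\p^1\times\A^1$ along $T_1\times\{0\}$.
We view it as a family of curves over $\A^1$, with parameter $b$.
For $b\neq0$ the fiber $\cC_b$ is $\p^1$. The fiber $\cC_0$ is a comb.
Its handle $L$ is the birational transform of $\p^1\times\{0\}$, and over $\bar k$
it has one tooth $E_f$ for each $f\in T_1(\bar k)$.
The function $b/h$ identifies the exceptional divisor with $\p^1\times T_1$,
in such a way that each tooth meets $L$ at its point $0$.
Let $s\subset\cC$ be the section $\{0\}\times\A^1$.
It meets $\cC_0$ at a smooth point of the handle.

Define $\phi_0:\cC_0\to X$ to be the constant map to $x$ on $L$
and the universal map on $\p^1\times T_1$. Thus $\phi_0$ restricts to $f$ on $E_f$,
and it is defined over $k$.

\begin{claim}\label{vanish.claim}
Let $\phi:(\cC_0)_{\bar k}\to X$ be constant on the handle and very free on
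every tooth. Let $c$ be the point $\infty$ of one of the teeth. Then
$$
H^1(\cC_0,\phi^*T_X(-s))=H^1(\cC_0,\phi^*T_X(-s-c))=0.
$$
\end{claim}

Indeed, let $\mathcal E$ be either of the two bundles. There is an exact sequence
$$
0\to\bigoplus_f \mathcal E|_{E_f}(-1)\to \mathcal E\to \mathcal E|_L\to0.
$$
On the right we have a sum of copies of $\cO(-1)$.
Each term on the left is an ample bundle twisted by $\cO(-1)$ or by $\cO(-2)$.
None of these has any $H^1$, which proves the claim.

Consider the scheme of pairs $(b,\phi)$, where $\phi:\cC_b\to X$
sends $s$ to $x$ and $H^1(\cC_b,\phi^*T_X(-s))=0$.
It is smooth over $\A^1$ by (\ref{known.say}.5).
Let $H$ be its connected component containing $(0,\phi_0)$.
Being smooth and connected, with a $k$-point, $H$ is geometrically irreducible.
All maps in $H$ have the same degree as $\phi_0$, and this is at most
$d\deg T+d_0B(d_0)$.
\end{say}

\begin{say}[Step 3: the moving point]\label{step3.say}
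Let $\cC^\circ\subset\cC$ be the complement of $s$ and of the nodes of $\cC_0$.
Let
$$
\overline V\subset H\times_{\A^1}\cC^\circ
$$
be the open set of triples $(b,\phi,c)$ with $H^1(\cC_b,\phi^*T_X(-s-c))=0$.
We apply (\ref{known.say}.5) over the base $\cC^\circ$, to the two sections given by
$s$ and by the diagonal. It shows that $(b,\phi,c)\mapsto(c,\phi(c))$
is a smooth morphism $\overline V\to\cC^\circ\times X$.
Since $\cC^\circ$ is smooth over $\A^1$, the morphism
$$
\overline V\to\A^1\times X,\qquad (b,\phi,c)\mapsto(b,\phi(c))
\eqno{(*)}
$$
is smooth as well.

Let $V\subset\overline V$ be the open set where $b\neq0$.
It is dense because $(*)$ is smooth. It is also an open subset of $H\times\p^1$,
and $\overline V$ is nonempty by (\ref{vanish.claim}).
So $V$ and $\overline V$ are geometrically irreducible.

For $(b,\phi,c)\in V$ we have $\cC_b=\p^1$ and $H^1(\p^1,\phi^*T_X(-2))=0$,
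so $\phi$ is very free. The automorphism $\lambda\mapsto\lambda/(1+c^{-1}\lambda)$
of $\p^1$ fixes $0$ and takes $\infty$ to $c$. Composing $\phi$ with it
defines a morphism $V\to M_x$ for which $\ev(b,\phi,c)=\phi(c)$.
The bound (\ref{onepoint.prop}.3) was noted in Step 2, and $\ev$ is smooth by $(*)$.

To study the generic fiber of $\ev$, we pass to $\bar k$.
For $g'\in G$, let $\phi_{g'}:\cC_0\to X$ be equal to $g'$ on the tooth $E_g$
and to $\phi_0$ elsewhere. By (\ref{vanish.claim}), and since $G$ is
connected, all these maps lie in $H$. Marking the point $\infty\in E_g$,
we get a morphism
$$
G\to\overline V_{\bar k},\qquad g'\mapsto(0,\phi_{g'},\infty),
$$
which commutes with the maps to $X$.

Let $\eta$ be the generic point of $X_{\bar k}$. The fiber $\overline V_\eta$
is smooth and irreducible. Thus its geometric components are disjoint, and the
absolute Galois group of $\bar k(X)$ permutes them transitively.
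Since $G_\eta$ is geometrically irreducible, its image lies in exactly one
of them, and this one is Galois invariant. So it is the only one.
This proves (\ref{onepoint.prop}.1).

Finally, let $K$ be large and $f\in T(K)$. The tooth $E_f$ is defined over $K$.
Marking its point $\infty$ gives a point of $\overline V(K)$
lying over $f(\infty)\in X(K)$. Let $Y$ be the connected component
through this point of the fiber of $\overline V_K\to X_K$ over $f(\infty)$.
By $(*)$, $Y$ is smooth over $\A^1_K$, so $Y\cap V_K$ is open and nonempty.
As $K$ is large, $Y\cap V_K$ has a $K$-point.
This gives (\ref{onepoint.prop}.2) and completes the proof of
(\ref{onepoint.prop}).\qed
\end{say}

\begin{say}[Step 4: end of the proof of (\ref{geom.thm})]\label{step4.say}
Apply (\ref{onepoint.prop}) to $x$ and $T\subset M_x^{\leq d}$, and call the result
$V$.

The double cover $\rho(\lambda)=\lambda+\lambda^{-1}$ of $\p^1$ sends both
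$0$ and $\infty$ to $\infty$. So $f\mapsto f\circ\rho$ defines a morphism
$T\to M_{y,y}^{\leq 2d}$. Its reduced image $T'$ is finite and \'etale over $k$.
Apply (\ref{onepoint.prop}) to $y$ and $T'\subset M_y^{\leq 2d}$, and call the
result $V'$. Set
$$
W:=V\times_X V'.
$$

The morphism $W\to X$ is smooth, so every irreducible component of $W_{\bar k}$
dominates $X_{\bar k}$. Its generic fiber is a product of two
geometrically irreducible varieties, hence geometrically irreducible.
This proves (\ref{geom.thm}.1), and (\ref{geom.thm}.2) holds by construction.

If $K$ is large and $T(K)\neq\emptyset$, then $T'(K)\neq\emptyset$ too.
By (\ref{onepoint.prop}.2), each of $V$ and $V'$ has a $K$-point
lying over $y$. Together they give a $K$-point of $W$.
Lastly, (\ref{geom.thm}.4) follows from (\ref{onepoint.prop}.3), since
$d_0$ and $B(d_0)$ are valid over all extensions of $k$.\qed
\end{say}

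\begin{say}[Proof of (\ref{finite.cor})]
As in (\ref{main.proof}), there is a $W$ over $k$ as in (\ref{geom.thm})
with $W(k_v)\neq\emptyset$ for $v\in S$.
By \cite{LW} and Hensel's lemma, $W(k_v)\neq\emptyset$ for all but finitely many $v$.
Using Chebotarev's theorem, enlarge $S$ to a finite set $S_1$ such that $W$ has
a point at every place of $S_1$, and every conjugacy class of $\gal(E/k)$
is the Frobenius class of an unramified place in $S_1$.

All these classes act trivially on the Galois extension $E\cap k^{S_1}$,
so $E\cap k^{S_1}=k$. By (\ref{known.say}.3), $W$ has a point over $k^{S_1}$.
The Galois closure of its field of definition is the extension we want.\qed
\end{say}

\begin{say}[Proof of (\ref{PRC.thm})]
By a {\it closure} we mean a real (resp.\ $p$-adic) closure of $K$,
taken up to $K$-isomorphism.
Assume that $x,y\in X(K)$ are R-equivalent over every closure $F$.
By (\ref{known.say}.1), for each $F$ there is a closed point $t_F\in M_{x,y}$
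whose residue field embeds into $F$ over $K$.

We claim that some finite union $T$ of the points $t_F$ has a point in every
closure. Otherwise, for each finite set $\Phi$ of closures, there is a closure
$F_\Phi$ which contains no copy of $K(t_F)$ for any $F\in\Phi$.
Take the ultraproduct of the $F_\Phi$ along an ultrafilter containing
all the sets $\{\Phi: F\in\Phi\}$. It is a real (resp.\ $p$-adically) closed
extension of $K$ which contains no copy of any $K(t_F)$.
The relative algebraic closure of $K$ in it is again real
(resp.\ $p$-adically) closed; see \cite{PR} for the $p$-adic case.
So it is a closure $F_0$, and it contains a copy of $K(t_{F_0})$.
This is a contradiction.

Apply (\ref{geom.thm}) to this $T$. The variety $W$ has a point in every closure,
hence in $K$. Therefore $x$ and $y$ are R-equivalent. The converse is clear.\qed
\end{say}

\begin{say}[Zero cycles and symmetric powers]\label{sym.say}
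Let $X$ be a smooth, projective, rationally connected variety over a field $k$
of characteristic 0, and let $F\supset k$ be a field.
The $F$-points of $\Sym^nX$ are the effective zero cycles of degree $n$ on $X_F$.
Two such cycles $z,z'$ are rationally equivalent if and only if there are an
effective cycle $w$, of some degree $m$, and an $F$-morphism
$$
\psi:\p^1\to\Sym^{n+m}X\quad\mbox{with}\quad\psi(0)=z+w,\quad\psi(\infty)=z'+w
$$
(cf.\ \cite[1.6]{Fulton}). We are free to add any effective cycle to $w$.

We cannot apply (\ref{main.thm}) to $\Sym^nX$ directly, since it is usually singular.
Instead, let $U_n\subset\Sym^n(X\times\A^1)$ be the open set where the
$n$ coordinates in $\A^1$ are distinct. It is smooth and geometrically irreducible.
Choose a smooth projective compactification $Y_n\supset U_n$ such that the projection
extends to a morphism $\pi:Y_n\to\Sym^nX$.
Being dominated by $(X\times\p^1)^n$, the variety $Y_n$ is rationally connected.

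Let $z=\sum m_PP$ be an effective cycle of degree $n$ on $X_F$.
A lifting of $z$ to $\Sym^n(X\times\A^1)$ is given by a monic polynomial
of degree $m_P$ over $F(P)$ for each $P$. So the liftings of $z$ to $U_n(F)$
are parametrized by the $F$-points of a nonempty open subset of an affine space.
Such liftings exist, and any two are R-equivalent in $Y_n$. We write
$$
\cl z\in Y_n(F)/R
$$
for their common class. It is compatible with extensions of $F$.
\end{say}

\begin{lem}\label{sym.lem}
With the notation of (\ref{sym.say}), the following hold.
\begin{enumerate}
\item If $\cl z=\cl{z'}$, then $z$ and $z'$ are rationally equivalent.
\item If $F$ is a local field, then $z\mapsto\cl z$ is locally constant on
$(\Sym^nX)(F)$.
\item If $F$ is a local field and $\psi:\p^1\to\Sym^nX$ is an $F$-morphism, then
$\cl{\psi(0)}=\cl{\psi(\infty)}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), push a chain of rational curves in $Y_n$ forward by $\pi$.

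For (2), it is enough to show that every convergent sequence $z_j\to z$
has a term with $\cl{z_j}=\cl z$.
Write $z_j=(\xi_j)_*[\spec A_j]$, where $A_j$ is an \'etale $F$-algebra of degree $n$
and $\xi_j\in X(A_j)$. Up to isomorphism there are finitely many such algebras $A$,
and each $X(A)$ is compact. Passing to a subsequence, we may assume that
$A_j=A$ for all $j$ and that $\xi_j\to\xi\in X(A)$. Then $z=\xi_*[\spec A]$.

The Weil restriction $\Res_{A/F}X_A$ is smooth, projective and rationally connected.
By (\ref{known.say}.2), its points $\xi_j$ and $\xi$ are R-equivalent for large $j$.
A generator of the algebra $A$ gives an embedding $\spec A\to\A^1$, hence a
morphism $\Res_{A/F}X_A\to (U_n)_F$. It takes $\xi_j$ and $\xi$
to liftings of $z_j$ and $z$. So $\cl{z_j}=\cl z$ for large $j$.

For (3), view the generic point of $\psi$ as a cycle over $F(t)$ and lift it to
$U_n(F(t))$. The lifting extends to a morphism $\p^1\to Y_n$ over $\psi$,
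which sends all but finitely many points into $U_n$.
Hence $\cl{\psi(t)}$ is constant outside a finite subset of $\p^1(F)$.
By (2), it is constant on all of $\p^1(F)$.
\end{proof}

\begin{say}[Proof of (\ref{CH.thm})]
A zero cycle on $X_{k^S}$ is defined over a finite extension of $k$, so the map
is well defined. In both parts of the proof we use (\ref{main.rem}.1)
to replace $k$ by a suitable finite extension inside $k^S$.

For surjectivity, we may then assume that the given function on $\Sigma_v$
is constant, equal to the class of $z_v-z'_v$, where $z_v,z'_v$ are effective
cycles of the same positive degree on $X_{k_v}$.
Adding a multiple of $z'_v$ to both, we arrange that this degree $n$
is the same for all $v\in S$. By (\ref{sym.lem}.2), the set
$$
\{u\in U_n(k_v): \cl{\pi(u)}=\cl{z_v}\}
$$
is open and nonempty. So (\ref{known.say}.3) and (\ref{sym.lem}.1) give
an effective cycle $z$ of degree $n$ on $X_{k^S}$ such that $\sigma(z)$ is
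rationally equivalent to $z_v$ for all $v\in S$ and $\sigma\in\Sigma_v$.
In the same way we get $z'$ from the $z'_v$. Then $z-z'$ has the required image.

For injectivity, let $z,z'$ be effective cycles of degree $n\geq 1$, defined over
$k$, which are rationally equivalent over $k_v$ for every $v\in S$.
By (\ref{sym.say}) and (\ref{sym.lem}.3), there are effective cycles $w_v$
on $X_{k_v}$, which we can take to be of a common degree $m\geq 1$, such that
$\cl{z+w_v}=\cl{z'+w_v}$. Thus
$$
\Omega_v:=\{u\in U_m(k_v): \cl{z+\pi(u)}=\cl{z'+\pi(u)}\}
$$
is nonempty, and it is open by (\ref{sym.lem}.2).
Choose $u\in U_m(k^S)$ as in (\ref{known.say}.3) and set $w=\pi(u)$.
The classes
$$
\cl{z+w},\ \cl{z'+w}\in Y_{n+m}(k^S)/R
$$
become equal under every $\sigma\in\Sigma_v$, $v\in S$.
By (\ref{main.thm}), applied to $Y_{n+m}$, they are equal.
Now (\ref{sym.lem}.1) shows that $z-z'$ vanishes in $\CH_0^0(X_{k^S})$.\qed
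\end{say}

\end{document}
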